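# Two asymptotic laws for the breakdown of saddle tori in quasi-periodically forced twist maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let an area-preserving twist map be forced by a Diophantine rotation of $\mathbb T^d$. We follow a saddle invariant torus in a parameter until it breaks down. We consider the case where the limit torus is continuous and has a positive Lyapunov exponent, so that its stable and unstable bundles collide.

We show that, wherever this behaviour is robust, there are generically just two possibilities. Either the minimum angle between the bundles vanishes like a square root, and the limit torus is Lipschitz with dense corners. Or the angle vanishes linearly, and the limit torus is exactly $1/3$-Hölder. No large coupling is assumed. Both cases occur in open sets of families.

## 1. Introduction

Consider a twist map of the plane, forced by a rotation of $\mathbb T^d$:
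$$F_t(\theta,x,y)=(\theta+\omega,\ f_t(\theta,x)-y,\ x),$$
where $t$ is a parameter. The forced standard map and the forced area-preserving Hénon map have this form. By a *torus* of $f_t$ we mean a continuous function $K:\mathbb T^d\to\mathbb R$ with
$$K(\theta+\omega)+K(\theta-\omega)=f_t(\theta,K(\theta)).$$
Its *graph* $\{(\theta,K(\theta),K(\theta-\omega))\}$ is invariant. The derivative along the graph is the Schrödinger cocycle
$$\begin{pmatrix}V(\theta)&-1\\1&0\end{pmatrix},\qquad V(\theta)=\partial_xf_t(\theta,K(\theta)).$$
We write $L(K)\ge0$ for its Lyapunov exponent, and call $K$ *hyperbolic* if the cocycle is uniformly hyperbolic. A hyperbolic torus is smooth, persists under perturbation, and carries continuous stable and unstable bundles.

How does such a torus cease to exist? Haro and de la Llave [HL1] found numerically that the bundles can collide while the exponent stays positive. They observed power laws for the minimum angle and for the exponent, and the powers appeared to be universal.

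Bjerklöv and Saprykina [BS] proved a linear law for the angle in a class of cocycles. Ohlson Timoudas [OT] proved it at the lowest energy of Schrödinger cocycles with a large $C^2$ potential, and estimated the blow-up of the invariant directions. A square-root law for the exponent in that setting was obtained in [FO].

In those theorems the cocycle is prescribed and depends smoothly on the parameter. For a saddle torus of a nonlinear map, the cocycle is read off from the torus, and the torus loses its own regularity at the collision. Figueras and Haro [FH] studied this situation numerically. They distinguished a smooth bifurcation from two non-smooth scenarios, which they called *spiky* and *folding*. Figueras and Strängberg [FS] used the anti-integrable limit to show that a non-smooth folding bifurcation does occur. We know of no earlier proof of a scaling law for these tori, nor of any result that limits the possible scenarios.

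## 2. Our results

Throughout, $\omega$ is Diophantine:
$$\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge\kappa|k|^{-\tau}\quad\text{for all }k\in\mathbb Z^d\setminus\{0\},$$
with $\kappa>0$ and $\tau\ge1$. Fix an integer $p\ge5$. A *family* is a $C^p$ function $f(\theta,t,x)=f_t(\theta,x)$ on $\mathbb T^d\times[0,2]\times\mathbb R$ with bounded derivatives of orders $1,\dots,p$. We use the $C^p$ distance.

Let $\mathcal U$ be an open set of families, with a hyperbolic torus $K_{f,0}$ of $f_0$ chosen continuously in $f$. It continues as a hyperbolic torus $K_t=K_{f,t}$ on a maximal interval $0\le t<t_*(f)$. The function $t_*$ is lower semicontinuous.

We say that $f$ has a *collision* if $t_*(f)<2$ and the following hold.

- The tori $K_{\tilde f,t}$ converge uniformly to a torus $K_*$ as $(\tilde f,t)\to(f,t_*(f))$ with $t<t_*(\tilde f)$.
- $L(K_*)>0$.

The torus $K_*$ is not hyperbolic, since otherwise it could be continued. Let $\delta(t)$ be the minimum angle between the bundles of $K_t$, and put $\sigma=t_*-t$. Below, $\sim$ means that the ratio tends to $1$ as $\sigma\searrow0$. The letters $c,C$ denote positive constants depending on the family.

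**Theorem 2.1 (Main result).** *Suppose that every family in $\mathcal U$ has a collision. Then $\mathcal U$ contains two disjoint open sets $\mathcal S$ and $\mathcal F$, whose union is dense in $\mathcal U$, with the following properties.*

**(S) Spiky breakdown.** *For $f\in\mathcal S$,*
$$\delta(t)\sim c\,\sigma^{1/2},\qquad \|K_t\|_{C^1}\le C,\qquad \|K_t\|_{C^2}\asymp\sigma^{-1/2}.$$
*The graph of $K_*$ is Lipschitz, and is non-differentiable over every point of a dense orbit. If $d=1$, then $L(K_t)$ has a limit $L_*$, and $L(K_t)-L_*\sim c\,\sigma^{1/2}$.*

**(F) Folding breakdown.** *For $f\in\mathcal F$,*
$$\delta(t)\sim c\,\sigma,\qquad \max|\nabla K_t|\sim c\,\sigma^{-1}.$$
*The graph of $K_*$ is $1/3$-Hölder, and has no larger Hölder exponent over any open set. If $d=1$, then $L(K_t)$ has a limit $L_*$, and $|L(K_t)-L_*|\le\sigma|\log\sigma|^C$ for small $\sigma$.*

Both classes occur. Put $v_0(\theta)=d^{-1}\sum_j\cos2\pi\theta^j$. Polynomials in $x$ are understood to be cut off for large $|x|$.

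**Theorem 2.2.** *Let $\lambda$ be large. Consider the forced Hénon, standard and Duffing families*
$$\lambda\big(x^2+tv_0-1\big),\qquad 2x+\lambda\Big(\sin x-t\,\frac{1+v_0}2\Big),\qquad \lambda\big(x^3+(1-tv_0)x-\sin2\pi\theta^1\big).$$
*Start from the torus close to $1$, to $0$, and to the unique zero of $f_0(\theta,\cdot)$, respectively. These families, and all sufficiently close ones, have a collision. It obeys (S) in the first two cases and (F) in the third.*

**Remark.** In [OT, FO] the angle and the Lyapunov exponent have the powers $1$ and $1/2$. Neither nonlinear class has this pair. So the powers are universal only within each class, and the linear law for the angle fails on an open set of families.

**Remark.** Theorem 2.1 classifies collisions; it does not say that every breakdown is one. We do not treat limits that are discontinuous or have zero exponent, dissipative maps, or the analytic topology.

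## 3. Outline of the paper

Section 4 fixes notation, and Section 5 explains the ideas. In Section 6 we list three assumptions, derive the laws from them, and prove Theorem 2.2. In Section 7 we show that the assumptions hold on a dense union of balls in $\mathcal U$. Appendix A contains the inductive construction used in Section 6. Appendix B contains a finite-dimensional perturbation lemma used in Section 7.

## 4. Notation, assumptions and basics

### 4.1 Diophantine rotations

Write $\theta_n=\theta+n\omega$. We use two standard facts. First, $|n\omega|\ge\kappa|n|^{-\tau}$ for $n\neq0$. Second, every orbit segment of length $\rho^{-C}$ meets every ball of radius $\rho\le1/2$. The second follows by writing a bump function at scale $\rho$, minus its mean, as the coboundary of a function of size polynomial in $1/\rho$.

If $I$ is a ball, $cI$ is the concentric ball with $c$ times the radius.

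### 4.2 Basic notation

The orbit on the torus is $x=x(\theta,t)=(K_t(\theta_n))_{n\in\mathbb Z}$. The linearized operator is
$$(Hu)_n=V(\theta_n)u_n-u_{n+1}-u_{n-1},$$
and $\mathsf G(m,n)$ is its Green function. Norms are supremum norms unless indicated, and $\mathbf e_n$ are the unit sequences.

A torus is hyperbolic if and only if $Hu=0$ has no non-zero bounded solution for any $\theta$; see [J]. In that case $H^{-1}$ is uniformly bounded on $\ell^\infty$. By the implicit function theorem, the torus is then locally unique and survives perturbations of size $c\|H^{-1}\|^{-2}$. It is also $C^p$ in $(\theta,t)$; see [HL2]. For a direction $v$ in the $(\theta,t)$-space,
$$H\,\partial_vx=-\partial_vf,\tag{4.1}$$
where the right side is evaluated along the orbit.

### 4.3 Spikes, cusps and models

Let $g(\theta,t,s)$ be a scalar function. On $g$, subscripts $\theta,t,s$ denote partial derivatives. A point $z_c=(\theta_c,t_c,s_c)$ is *critical* if $g=g_s=0$ there and the matrix $\partial_{(\theta,s)}(g,g_s)$ has rank at most one. There are two kinds.

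- **(S)** $g_\theta=0$. If $g_{ss}\ne0$, let $\hat s(\theta,t)$ solve $g_s=0$. Put $\zeta=\theta-\theta_c$ and $\mathcal D=-2g_{ss}(z_c)\,g(\theta,t,\hat s)$.
- **(F)** $g_\theta\ne0$, $g_{ss}=0$, and $g_{s\theta}$ is parallel to $g_\theta$. Take orthonormal coordinates $\theta-\theta_c=(\theta^1,\theta')$ with $g_\theta(z_c)$ along the first axis. Locally $\{g=0\}$ is a graph $\theta^1=\Theta(\zeta,t)$ over $\zeta=(s-s_c,\theta')$. Let $\mathcal D$ be $g_s$ on this graph.

In both cases, with $\sigma=t_c-t$ and a quadratic form $Q$,
$$\mathcal D=a\sigma+Q(\zeta)+o(|\sigma|+|\zeta|^2).$$
The point is *$\eta$-nondegenerate* if $|a|,|\det Q|\ge\eta$, and in addition $|g_{ss}|\ge\eta$ in case (S), or $|g_\theta|,|g_{sss}|\ge\eta$ in case (F). It is *terminal* if moreover $aQ$ is positive definite, with $a>0$ in case (S). We then call it a *spike* and set $\mu=1/2$, or a *cusp* and set $\mu=1$.

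A *branch* is a continuous solution $s=\xi(\theta,t)$ of $g=0$. We write $D$ for $g_s$ on the branch. Near a spike there are two branches for $t\le t_c$, and by Taylor's formula
$$D^2=(1+o(1))\mathcal D,\qquad \xi-\hat s=(1+o(1))D/g_{ss}.\tag{4.2}$$
Near a cusp there is one, because $\partial_s\Theta=-g_s/g_{\theta^1}$ does not change sign. In both cases a point $z$ on the branch satisfies
$$|D|=(1+o(1))\big(|a|\sigma+|Q(\zeta)|\big)^\mu,\qquad |z-z_c|\le C|D|^{1/(2\mu)}.\tag{4.3}$$

Let $I$ be a ball and $T=[t_0,t_1]$. A function $g$ on $\bar I\times T\times\mathbb R$ is an *$\eta$-model* if $\|g\|_{C^4}\le1/\eta$ and the following hold.

- It has an $\eta$-nondegenerate terminal point $z_c$, with $B(\theta_c,\eta)\subset\frac12I$ and $t_0+\eta\le t_c\le t_1-\eta$.
- It has a branch through $z_c$ over $\bar I\times[t_0,t_c]$, with $|D|\ge\eta(\sigma+|\theta-\theta_c|^2)$.

**Lemma 4.1.** *There is a $C$ such that, if $g$ is an $\eta$-model with $\eta$ small and $\|\tilde g-g\|_{C^4}\le\eta^C$, then $\tilde g$ is an $\eta^C$-model of the same type. Its terminal point is within $\eta^{-C}\|\tilde g-g\|_{C^4}$ of $z_c$.*

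*Proof.* The equations $\mathcal D=\nabla_\zeta\mathcal D=0$ have an invertible Jacobian in $(\zeta,t)$, with inverse polynomially bounded in $1/\eta$. So the terminal point persists. The relative errors in (4.2) and (4.3) are at most $\eta^{-C}|z-z_c|$, which gives the branch on a neighbourhood of polynomial size. Outside a smaller such neighbourhood, $|D|$ is at least a power of $\eta$, and the old branch persists by the implicit function theorem. $\square$

## 5. Ideas and sketch of the proof

### 5.1 Two model examples

If we drop the coupling between sites, a torus is a branch of a scalar equation $g=0$, and $|g_s|$ plays the role of the angle. For $g=s^2-\theta^2-\sigma$, the minimum of $g_s$ is $2\sqrt\sigma$ and the limit branch is $|\theta|$. For $g=s^3+\sigma s-\theta$, the minimum is $\sigma$ and the limit branch is $\theta^{1/3}$.

The difficulty is to show that one scalar equation governs the true problem. A priori we have no modulus of continuity for $K_*$, and many sites could degenerate together.

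### 5.2 Sketch of the construction and proof

A positive exponent provides a small ball of phases at which orbits can be cut with exponentially small error. The resulting blocks have subexponential length.

Since $t_*$ is lower semicontinuous, for a dense set of families a ball of perturbations with hyperbolic tori touches the breakdown from inside. A degree argument turns the mere existence of these tori into bounds on $H^{-1}$. The normal vector of the ball then forces all degenerate blocks to pass through one place. This gives the scalar equation, and a further perturbation makes it a model.

Perturbing a derivative without moving an orbit is an idea of Franks [F]. The induction in Appendix A is in the tradition of [Y, B]. Appendix B uses quantitative transversality in the spirit of [Yo]. Theorem 2.2 starts from the anti-integrable limit of [AA].

## 6. Proof of Main Theorem

### 6.1 List of assumptions

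A $C^5$ function $G(\theta,t,y)$, $y\in\mathbb R^{\mathbb Z}$, is a *relation* of *range* $N$ and *size* $B$ over a set of pairs $(\theta,t)$ if the following hold. It depends only on the $y_n$ with $|n|\le N$. Its derivatives of orders $1,\dots,5$ are bounded by $B$. For pairs in the set with $t<t_*$,
$$G(\theta,t,x)=0,\qquad \partial_yG(\theta,t,x)=H\psi,\qquad \operatorname{supp}\psi\subset[-N,N],\quad\|\psi\|_1\le B.$$
Differentiating the first identity and using (4.1) gives
$$\partial_vG=\langle\psi,\partial_vf\rangle.\tag{6.1}$$

Fix a weight $\beta:\mathbb T^d\to[\eta,1]$. A relation of the form $y_0-P$ is *contracting* if $|P|\le B$ and, everywhere,
$$\beta(\theta)\,|\partial_yP\cdot u|\le\tfrac12\sup_n\beta(\theta_n)|u_n|.$$
This holds automatically if $\|\partial_yP\|\le\eta/2$.

The assumptions concern a ball $I$ and an interval $T=[t_0,t_1]$ with $t_0<t_*$.

- **(A1)** Over $(\mathbb T^d\setminus\frac12I)\times T$ there is a contracting relation of range and size $1/\eta$.
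- **(A2)** Over $I\times T$ there is a relation $g(\theta,t,y_0)+\mathcal E(\theta,t,y)$ of range and size $1/\eta$, with $\|\mathcal E\|_{C^4}\le\eta^A$.
- **(A3)** $g$ is an $\eta$-model, and $|K_{t_0}-\xi(\cdot,t_0)|\le\eta^A$ on $I$.

**Proposition 6.1.** *There are $A$ and $\eta_0$, depending only on $\omega$, such that the following holds for $\eta\le\eta_0$. Under (A1)–(A3), the tori converge to a torus $K_*$ with $L(K_*)>0$. The laws (S) hold if $g$ has a spike, and the laws (F) hold if it has a cusp.*

**Proposition 6.2.** *In the setting of Theorem 2.1, every open subset of $\mathcal U$ contains a ball of families that satisfy (A1)–(A3), with some $\eta\le\eta_0$ and models of one type.*

Theorem 2.1 follows, with $\mathcal S$ and $\mathcal F$ the interiors of the sets of families obeying (S) and (F). We prove Proposition 6.1 in this section, using the following lemma from Appendix A.

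**Lemma 6.3.** *Under (A1)–(A3) there are:*

- *scales $N_{k+1}=N_k^b$, with $b\ge2$ fixed and $N_0$ a power of $1/\eta$;*
- *errors $\epsilon_0=\eta^A$ and $\epsilon_k=\exp(-N_k^{1/3})$, $k\ge1$;*
- *nested balls $I_k$, with $I_0=I$ and radius $r_k=N_k^{-2\tau}$ for $k\ge1$;*
- *a $1/N_0$-model $g_\infty$, of the same type as $g$, whose terminal point has $\theta_c\in\frac12I_k$ for all $k$.*

*For $t_0\le t\le t_c$ they satisfy the following.*

1. *For $k\ge1$, over $\mathbb T^d\setminus\frac12I_k$ there is a contracting relation $y_0-P_k$ of range $2N_{k-1}$ and size $N_{k+1}$.*
2. *Over $I_k$ there is a relation $G_k$ of range $2N_k$, with $\|G_k-g_\infty(\theta,t,y_0)\|_{C^4}\le3\epsilon_k^{1/2}$. The corresponding sequences satisfy $\|\psi_0\|_1\le1/\eta$ and $\|\psi_{k+1}-\psi_k\|_1\le\epsilon_k^{1/2}$.*
3. *If $\theta\in I_k$, $t<t_*$ and $t_c-t+|\theta-\theta_c|^2\ge\epsilon_k^{1/20}$, then $K_t(\theta)$ is within $\epsilon_k^{1/3}$ of the branch of $g_\infty$.*

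For any prescribed $C$ we may assume that $\epsilon_k\le N_{k+1}^{-C}$ for all $k$. From now on $g$ means $g_\infty$, and $\sigma=t_c-t$.

In the situation of item 3 we call $(\theta,t)$ *resolved at level $k$*. By item 2 and (6.1), we then have
$$H\psi_k=D\mathbf e_0+O(\epsilon_k^{1/4})\ \text{ in }\ell^1,\qquad \langle\psi_k,\partial_vf\rangle=\partial_vg+O(\epsilon_k^{1/4}),\tag{6.2}$$
with errors much smaller than $\eta|D|$. A pair with $\theta\in I\setminus\{\theta_c\}$ is resolved at the last level for which $\theta\in I_k$. A pair $(\theta_c,t)$ with $t<t_c$ is resolved at all large levels.

### 6.2 Continuing the torus

Let $t<\min(t_*,t_c)$ and $u\in\ell^\infty$. For $\theta\in I$, (6.2) gives
$$\beta(\theta)|u_0|\le|\langle\psi_k,Hu\rangle|/|D|+\tfrac12\sup_n\beta(\theta_n)|u_n|.$$
For $\theta\notin I$, (A1) gives the same inequality, with first term $|\langle\psi,Hu\rangle|$. Take the supremum along an orbit. By (4.3) we obtain
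$$\|H^{-1}\|\le C\sigma^{-\mu},\qquad \|\partial_vK_t\|\le C\Big(1+\sup_{\theta\in I}\frac{|\partial_vg|}{|D|}\Big).\tag{6.3}$$
In particular $t_*\ge t_c$. If $\partial_vg(z_c)=0$, then (4.3) improves the second bound to $C\sigma^{1/2-\mu}$.

At a spike, this gives $\|\nabla K_t\|\le C$ and $\|\partial_tK_t\|\le C\sigma^{-1/2}$. So $K_t$ converges uniformly to a Lipschitz torus $K_*$ as $t\nearrow t_c$.

At a cusp, choose $v=(v',1)$ with $\partial_vg(z_c)=0$. Then $\|\partial_vK_t\|\le C\sigma^{-1/2}$ and $\|\nabla K_t\|\le C/\sigma$. To compare two phases at distance $h$, move both back along $v$ for time $h^{2/3}$. The difference is at most $Ch^{1/3}+Ch\cdot h^{-2/3}$. So the tori are uniformly $1/3$-Hölder and converge uniformly to some $K_*$.

In both cases,
$$\|K_t-K_{t'}\|\le C|t-t'|^{1/3},\tag{6.4}$$
where $C$ depends only on $\eta$ and $\|f\|_{C^2}$.

### 6.3 Treating the dominant term

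Given a small $\sigma$, let $k$ be least with $\epsilon_k^{1/20}\le\sigma$. All of $I_k$ is then resolved at level $k$, with errors $O(\sigma^5)$. Write $\mathcal L$ for a power of $\log(1/\sigma)$, which may change from line to line. Then $N_{k+1}\le\mathcal L$.

For fixed $j$, the sequence $\psi_j$ is obtained from $H\psi_j=\partial_yG_j$ by recursion from the end of its support. So it extends continuously to $t=t_c$, as do all the relations. By item 2, $\psi_k(\theta,t)$ converges in $\ell^1$ to a sequence $\phi$ as $\sigma\to0$, uniformly for $\theta\in I_k$. At $(\theta_c,t_c)$, (6.2) gives
$$H\phi=0,\qquad\langle\phi,\partial_vf\rangle=\partial_vg(z_c).$$
Since $(g_\theta,g_t)\ne0$ at $z_c$, we have $\phi\neq0$. Hence $K_*$ is not hyperbolic, and $t_*=t_c$. Item 1 applies at every site $n\ne0$, so the weighted supremum of $|\phi|$ is attained at $0$. Thus $\phi_0\ne0$.

Now fix any $\theta$, and let $i$ run over the sites with $\theta_i\in I_k$. Let $\psi^i$ be $\psi_k(\theta_i,t)$ shifted to the site $i$, and put $D_i=D(\theta_i,t)$. The supports of the $\psi^i$ are far apart, by the Diophantine condition. We claim that, as operators on $\ell^\infty$,
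$$H^{-1}=\sum_i\frac{\psi^i\otimes\psi^i}{D_i\,\psi^i_i}+O(\mathcal L).\tag{6.5}$$

Indeed, let $Hu=h$ with $\|h\|\le1$. By (6.2) and (6.3), $D_iu_i=\langle\psi^i,h\rangle+O(\sigma^4)$. The sequence $u'=u-\sum_i(u_i/\psi^i_i)\psi^i$ vanishes at every site $i$, and $\|Hu'\|\le C$. Applying item 1 at the other sites gives $\|u'\|\le CN_{k+1}$. This proves (6.5).

### 6.4 The angle and the norms

Express $\mathsf G$ through the stable and unstable solutions. Then $1/\sin\angle$ is, up to $O(1)$, the Hilbert–Schmidt norm of the restriction of $\mathsf G$ to the sites $\{-1,0\}$. By (4.3), $\min_{I_k}|D|\sim(|a|\sigma)^\mu$. So (6.5) gives
$$\delta(t)\sim\frac{|\phi_0|}{\max_n(\phi_n^2+\phi_{n-1}^2)}\,(|a|\sigma)^\mu.$$
At a cusp, (4.1) and (6.5) give in the same way
$$\max|\nabla K_t|\sim\frac{\|\phi\|_\infty\,|g_\theta(z_c)|}{|\phi_0|\,|a|\,\sigma}.$$

At a spike, differentiating (4.1) gives $\|K_t\|_{C^2}\le C\|H^{-1}\|\le C\sigma^{-1/2}$. By (4.2), the second difference of $\xi$ at $\theta_c$, with step $\sqrt\sigma$, is at least $c\sqrt\sigma$ in absolute value. Since $K_t=\xi+O(\sigma^5)$ there, the matching lower bound follows.

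At $t=t_c$, item 3 gives $K_*=\xi+O(|\theta-\theta_c|^2)$. At a spike, (4.2) shows that $K_*$ has a conical singularity at $\theta_c$. At a cusp, $|\theta-\theta_c|\asymp|\xi-s_c|^3$ along the curve $\theta'=0$. The diffeomorphism $F_{t_*}$ carries these singularities along the dense orbit of $\theta_c$.

### 6.5 The Lyapunov exponent

We first show that $L(K_*)>0$. Let $\theta$ be typical, and let $Hu=0$ at $t=t_c$, with $u_0\neq0$. By item 1, from each site $n$ we can jump to a site where $\beta|u|$ is at least twice as large. The jump has length at most $2N_k$ if $\theta_n\notin I_{k+1}$. Start at $0$, and let $n_j$ be the position after $j$ jumps.

Since $\sum_kN_k|I_k|<\infty$, Birkhoff's theorem gives a $k_0$ such that the jumps longer than $2N_{k_0}$ cover a set of integers of density less than $1/2$. Hence $|n_j|\le4N_{k_0}j$ for large $j$, while $|u_{n_j}|\ge c2^j$. So $L(K_*)>0$.

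Now let $d=1$. For hyperbolic tori one has the standard formula
$$\frac{d}{dt}L(K_t)=\int\mathsf G(0,0)\,\big(\partial_t\partial_xf+\partial_x^2f\,\partial_tK\big)\,d\theta.\tag{6.6}$$
We insert (4.1) and (6.5), and integrate over the disjoint sets $I_k+n\omega$, $|n|\le2N_k$. The remaining phases contribute $O(\mathcal L)$.

At a spike, $\int_{I_k}|D|^{-1}\le\mathcal L$ and $\int_{I_k}D^{-2}\sim c\sigma^{-1/2}$. Therefore
$$\frac d{dt}L(K_t)=-\big(c\,g_t(z_c)\,S+o(1)\big)\sigma^{-1/2},\qquad S=\sum_n\phi_n^3\,\partial_x^2f.$$
It remains to see that $g_t(z_c)S>0$. Put $u=x(\theta_c,t)-x(\theta_c,t_c)$, so that $\|u\|\le C\sqrt\sigma$. Integrating (4.1) and (6.5) in $t$ shows that $u/\sqrt\sigma\to c_1\phi$ pointwise, for a real constant $c_1$. Taylor's formula at $t_c$ gives
$$Hu-\sigma\,\partial_tf+\tfrac12\partial_x^2f\,u^2=O(\sigma^{3/2}).$$
Pairing with $\phi$ yields $c_1^2S=2g_t(z_c)\neq0$, as required.

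At a cusp, we may replace $\partial_t$ by $\partial_v$ in (6.6), since translating the phase does not change $L$. We have $|\partial_vg|\le C|D|^{1/2}$, and $|d\theta|\asymp|D|\,|ds|$ on the branch. Hence
$$\Big|\frac d{dt}L(K_t)\Big|\le\mathcal L\Big(1+\int_{I_k}|D|^{-3/2}d\theta\Big)\le\mathcal L\Big(1+\int_{-1}^{1}\frac{ds}{\sqrt{\sigma+s^2}}\Big)\le\mathcal L.$$
Integration in $t$ completes the proof of Proposition 6.1. $\square$

### 6.6 Proof of Theorem 2.2

Let $g$ be the expression multiplying $\lambda$. Its branch has $g_s\ne0$ for $t\le1$, except at $(\theta,t)=(0,1)$. There it has a spike in the first two cases and a cusp in the third. So, after a cutoff in $s$, it is an $\eta$-model on a small ball $I$, with $t_0=0$ and $\eta$ independent of $\lambda$.

Take $G=\lambda^{-1}(f_t(\theta,y_0)-y_1-y_{-1})$, cut off for large $y$. Then $G=g+O(1/\lambda)$ and $\psi=\mathbf e_0/\lambda$. Each point of the branch is a zero of finite order in $s$. So locally in $(\theta,t)$ there are values of $s$ on both sides of it where $|g|$ is bounded below. For large $\lambda$ the torus cannot cross these values, and the cutoffs are inactive.

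This gives (A2) and (A3). Solving $G=0$ for $y_0$ outside $\frac12I$ gives (A1). All of this applies to nearby families too, so (6.4) is uniform among them. That gives the joint convergence in the definition of a collision. $\square$

## 7. Proof of assumptions

We prove Proposition 6.2. All perturbations are cut off for large $|x|$, which we omit from the notation.

### 7.1 Choosing a family

Let $\mathcal H$ be a Sobolev space on $\mathbb T^d\times\mathbb R$ that embeds in $C^{p+13}$. Start from a $C^\infty$ family in the given open set, and add small $t$-independent functions $w\in\mathcal H$.

A bounded lower semicontinuous function on a ball in a Hilbert space has a proximal subgradient at a dense set of points [CLSW, Ch. 1, Theorem 3.1]. So we find a family $f$ and a bounded linear functional $\ell$ with
$$t_*(f+w)\ge t_*+\ell(w)-C_*\|w\|^2$$
for all small $w$, where $t_*=t_*(f)$. For a parameter $\pi=(w,t)$, put
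$$|\pi|=\|w\|+|t-t_*|,\qquad\Delta(\pi)=t_*-t+\ell(w)-C_*\|w\|^2.$$
We call $\Delta$ the *depth*. It is concave. If $|\pi|$ is small and $\Delta(\pi)>0$, there is a hyperbolic torus $K^\pi=K_{f+w,t}$. It is continuous in $\pi$ and tends to $K_*$ as $|\pi|\to0$.

We have $\ell\ne0$. Otherwise the parameters $(f_{t_*}-f_{t_*-\sigma},\,t_*-\sigma)$ would have positive depth for small $\sigma>0$. Their tori are hyperbolic tori of the single map $f_{t_*}$. By local uniqueness they do not depend on $\sigma$, so $K_*$ would be hyperbolic.

Since $K_*$ is not hyperbolic, compactness gives a phase $\theta_*$ and a solution of $Hu^*=0$ over it with $u^*_0=\|u^*\|=1$.

Below, quantities depend on an integer $N\to\infty$. A quantity is *moderate* if it is at most $e^{o(N)}$, and *negligible* if it is at most $e^{-cN}$ for some $c>0$. The letter $R\ge1$ denotes a moderate quantity, which may change from line to line.

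From Section 7.4 on we pass freely to subsequences. Then each non-negative quantity is either negligible or at least $1/R$. Uniform statements are obtained by applying this to the worst case at each $N$.

### 7.2 Cutting orbits into blocks

Write $L=L(K_*)$. For $\rho>0$, call $(\tilde f,t)$ *admissible* if it is joined to $(f,t_*)$, within distance $\rho$, by a path of pairs with $t<t_*(\tilde f)$.

**Lemma 7.1.** *There are $\bar\theta$ and $\delta_0>0$, and for large $N$ an integer $b=(1+o(1))N$ and a radius $\rho=1/R$, with the following property. Let $|\theta-\bar\theta|\le2\rho$, and let $(\tilde f,t)$ be within $\rho$ of $(f,t_*)$. Let $y_0$ and $y_b$ be within $\delta_0$ of $K_*(\bar\theta)$ and $K_*(\bar\theta_b)$.*

*Then the orbit equations on $0<n<b$ have a solution depending smoothly on these data. Its Dirichlet Green function is bounded by $Re^{-L|m-n|/4}$. For admissible pairs, the orbit on the torus is the solution with its own boundary values. The same holds on a window to the left of $0$.*

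*Proof.* By Oseledets' theorem, for almost every $\theta$ the Green function along $K_*$ is defined by the decaying solutions $u^\pm$, and
$$|\mathsf G(m,n)|\le e^{-L|m-n|+o(|m|+|n|)}.$$
So $\Gamma(\theta)=1+\sup_ne^{L|n|/2}|\mathsf G(0,n)|$ satisfies $\Gamma(\theta_n)=e^{o(|n|)}$.

Also $\mathsf G(0,0)\ne0$ on a set of positive measure. Otherwise $u^+_nu^-_n=0$ for all $n$, and the zeros of $u^+$ and $u^-$ would alternate. That forces $V=0$ and $L=0$.

Hence, for some $C_0$, the set
$$\mathcal P=\{\theta:\ |\mathsf G(0,0)|\ge1/C_0,\ \ \Gamma(\theta_n)\le C_0e^{L|n|/4}\text{ for all }n\}$$
has positive measure. Take a typical $\bar\theta\in\mathcal P$. By Birkhoff's theorem there is a $b=(1+o(1))N$ with $\bar\theta_b\in\mathcal P$.

The Dirichlet Green function of $W=(0,b)$ is
$$\mathsf G_W(m,n)=\mathsf G(m,n)-\sum_{i,j\in\{0,b\}}\mathsf G(m,i)\,\big(\mathsf G|_{\{0,b\}}\big)^{-1}_{ij}\,\mathsf G(j,n).$$
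With $d_n=\min(n,b-n)$, it follows that
$$|\mathsf G_W(m,n)|\le C\,\Gamma_n\,e^{-L|m-n|/2},\qquad\Gamma_n=\min(e^{Ld_n/4},R).$$

The deviation $z$ from the orbit over $\bar\theta$ solves
$$z=\mathsf G_W\big(\text{boundary terms}+O(\rho)+O(\rho|z|+z^2)\big).$$
Consider the set $|z_n|\le C_1(\delta_0e^{-Ld_n/4}+\sqrt\rho)$. On it, $\Gamma_n(|z_n|+\rho)$ is as small as we wish, if $\delta_0$ is a small constant and $\rho=1/R$ is small. So the right side is a contraction of this set into its interior, in the corresponding weighted norm. A Neumann series gives the bound on the Green function.

Along an admissible path the boundary values of the torus stay within $\delta_0/2$, because $f$ has a collision. The set of phases and parameters where its orbit equals our solution is open and closed, and it contains $(\bar\theta,f,t_*)$. $\square$

Let $\gamma^+(y_0)$ be the value of this solution at site $1$, with $y_b$ frozen at $K_*(\bar\theta_b)$. Define $\gamma^-(y_0)$ at site $-1$ likewise. Freezing causes an error of at most $\epsilon=e^{-LN/5}$.

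Call $n$ a *cut* for $\theta$ if $|\theta_n-\bar\theta|\le2\rho$. There is a moderate $M=M_N\ge2N$, nondecreasing in $N$, such that any $M$ consecutive sites include one with $|\theta_n-\bar\theta|\le\rho$. We choose such cuts, so that they remain cuts for nearby phases.

A *block* is an interval $\Lambda=[c,c']$ between two cuts, of length at most $100M$. Its *phases* are the $\theta_n$ for $n$ in $\Lambda$ or in the two outer windows. For $y\in\mathbb R^\Lambda$, put
$$\Phi_n(y)=\tilde f_t(\theta_n,y_n)-y_{n+1}-y_{n-1},\qquad y_{c'+1}:=\gamma^+(y_{c'}),\quad y_{c-1}:=\gamma^-(y_c).$$
We extend $\gamma^\pm$ smoothly to $\mathbb R$. The map $\Phi$ is a gradient with moderate derivatives. Let $J$ be its symmetric Jacobian at the orbit. For admissible pairs, Lemma 7.1 gives
$$\Phi(x)=E(x),\qquad \|Ju-\partial_yE\cdot u\|\le R\|Hu\|.\tag{7.1}$$
Here $E$ is the freezing error, so $|E|\le\epsilon$. By interpolation, $\|\partial_yE\|\le R\epsilon^{1/2}$, and $E$ is negligible in $C^4$. More precisely, $Ju-\partial_yE\cdot u$ is a combination of the entries of $Hu$ on the block and its outer windows, with moderate coefficients.

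The phases of a block are $1/R$ apart. So there are bump functions $\chi_n(\theta)$ of moderate norm, equal to $1$ at $\theta_n$ and to $0$ at its other phases.

### 7.3 Estimates before the breakdown

**Lemma 7.2.** *If $|\pi|\le c\rho$ and $\Delta=\Delta(\pi)\ge\epsilon^{1/3}$, then $\|J^{-1}\|\le R/\Delta$ for every block, and $\|H^{-1}\|\le R/\Delta$.*

*Proof.* Fix a block, with orbit $x$. For $h,q\in\mathbb R^\Lambda$, add to $w$ the function
$$(\theta,y)\mapsto\sum_{n\in\Lambda}\chi_n(\theta)\big(q_n(y-x_n)-h_n\big).$$
The depth stays positive if $|h|,|q|\le\nu:=\Delta/R$. Let $X_q(h)$ be the orbit on the new torus. It is continuous in $(q,h)$, and $X_0(0)=x$. With $\Phi_q(y)=\Phi(y)+\operatorname{diag}(q)(y-x)$, we have
$$|\Phi_q(X_q(h))-h|\le\epsilon,\qquad|\Phi_q(x)|\le\epsilon.$$
Let $\mathbb B=\{|h|\le\nu\}$. Then $x\notin X_q(\partial\mathbb B)$, so $\deg(X_q,\mathbb B,x)$ does not depend on $q$.

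This degree is non-zero. Leray's product formula [D, Theorem 5.1] gives
$$1=\deg(\Phi\circ X_0,\mathbb B,0)=\sum_U\deg(X_0,\mathbb B,U)\,\deg(\Phi,U,0),$$
where $U$ runs over the bounded components of the complement of $X_0(\partial\mathbb B)$. In a non-zero term, $U$ lies in $X_0(\mathbb B)$ and contains a zero $X_0(h)$ of $\Phi$. Necessarily $|h|\le\epsilon$. The connected set $X_0(\{|h|\le\epsilon\})$ misses $X_0(\partial\mathbb B)$, so $U$ is the component of $x$.

Thus for each $q$ we have $x=X_q(h)$ for some $h$, and all such $h$ satisfy $|h|\le2\epsilon$. Suppose that $\|(J+q)^{-1}\|\le R/\nu$. Then $\Phi_q$ maps a neighbourhood of $x$ diffeomorphically onto a ball of radius $\nu^2/R\gg\epsilon$. By connectedness, $X_q(h)$ lies in this neighbourhood for $|h|\le5\epsilon$. There it is homotopic to $\Phi_q^{-1}$, with the boundary avoiding $x$. So the degree equals the sign of $\det(J+q)$, and this sign is the same for all such $q$.

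Suppose now that $J$ has an eigenvalue in $(-\nu/2,\nu/2)$. Consider the $|\Lambda|+1$ vectors
$$q=\alpha(1,\dots,1)+\tfrac34\nu\,(1,\dots,1,-1,\dots,-1).$$
Choose $|\alpha|\le\nu/4$ so that none of the matrices $J+q$ has an eigenvalue within $\nu/(10|\Lambda|^2)$ of zero. The number of negative eigenvalues differs between the first and the last matrix. It changes by at most one at each step. So the determinant changes sign, a contradiction.

This bounds $J^{-1}$. The bound on $H^{-1}$ follows from (7.1). $\square$

Choosing $N$ according to $t$, we get in particular
$$\|H^{-1}\|\le(t_*-t)^{-2}\quad\text{along }K_{f,t},\text{ for }t<t_*\text{ close to }t_*.\tag{7.2}$$

**Lemma 7.3.** *If $\varsigma$ is small, $|\pi|\le\varsigma$ and $\Delta(\pi)\ge\varsigma/4$, then $\|K^\pi-K_*\|\le\varsigma^{1/11}$.*

*Proof.* Let $\pi,\pi'$ be two such parameters. Choose $N$ with $\epsilon\asymp\varsigma^4$, so that $R=\varsigma^{-o(1)}$. Let $x,x'$ be their orbits on a block containing $0$. Put
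$$w_1(\theta,y)=\pm\chi_0(\theta)(y-x_0)^2(y-x'_0)^2,$$
with the sign chosen so that $\ell(w_1)\ge0$. The rectangle $[\pi,\pi']+\alpha w_1$, $0\le\alpha\le\alpha_1:=\sqrt\varsigma/R$, has depth at least $\varsigma/8$.

Adding $\alpha w_1$ changes neither $\Phi$ nor its Jacobian at $x$ and $x'$. By Lemma 7.2 and continuity, the orbit stays within $R\epsilon/\varsigma$ of $x$, respectively $x'$, on the two sides where $\alpha$ varies.

Let $\mathcal A(y,\pi)$ be a primitive of $\Phi$ in $y$, and $X$ the orbit. Around the rectangle,
$$0=\oint d\mathcal A=\oint\partial_\pi\mathcal A\,d\pi+\oint\Phi\cdot dX.$$
The last integral is at most $R\epsilon/\varsigma$, by Lemma 7.2. In the other one, the two sides parallel to $[\pi,\pi']$ contribute at most $R\varsigma$. The remaining two contribute
$$\alpha_1\int_{x_0}^{x_0'}w_1\,dy=\pm\alpha_1|x_0-x_0'|^5/30,$$
up to sign and an error $R\epsilon/\varsigma$.

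Hence $\|K^\pi-K^{\pi'}\|\le\varsigma^{1/10-o(1)}$. Sum this along the chain $\pi,\ (0,t_*-\varsigma/2),\ (0,t_*-\varsigma/4),\dots$ $\square$

### 7.4 Locating the collision

Call a block along $K_*$ *resonant* if $J$ has a negligible eigenvalue. By (7.1), every block over $\theta_*$ that contains $0$ is resonant.

**Lemma 7.4.** *The sets of phases of any two resonant blocks are at negligible distance.*

*Proof.* Otherwise there is a function $\chi(\theta)$ of moderate norm, equal to $0$ on the first set and to $1$ on the second. Fix $w_0$ with $\ell(w_0)=2$. One of the functions $\chi w_0$ and $(1-\chi)w_0$, call it $w_1$, has $\ell(w_1)\ge1$. It vanishes over all phases of one of the blocks.

The parameters $(\alpha w_1,t_*)$ have depth at least $\alpha/2$ for $0<\alpha\le\alpha_1=1/R$. On that block, $\Phi$ does not depend on $\alpha$. The orbits $X(\alpha)$, $0\le\alpha\le\alpha_1$, form a continuous path with $|\Phi(X(\alpha))|\le\epsilon$.

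By Lemma 7.2 the Jacobian at $X(\alpha_1)$ has a moderate inverse. So the path cannot leave the ball of radius $R\epsilon$ around $X(\alpha_1)$. Hence the Jacobian at $X(0)$ also has a moderate inverse, and the block is not resonant. $\square$

Fix a block $\Lambda_*$ over $\theta_*$ with $[-5M,5M]\subset\Lambda_*\subset[-6M,6M]$.

**Lemma 7.5.** *On $\Lambda_*$, the matrix obtained from $J$ by deleting row and column $0$ has a moderate inverse.*

*Proof.* Otherwise it has an eigenvector with negligible eigenvalue, supported, say, to the right of $0$. Extend it through the outer window by solving the Dirichlet problem, and by zero elsewhere. Normalize the result $u$ so that $\|u\|=|u_{n_1}|=1$.

Then $Hu$ is negligible except at $0$, where it equals $-u_1$. Since $\langle u^*,Hu\rangle=0$ and $u^*_0=1$, the number $u_1$ is negligible too. As $u_0=0$, the recursion shows that $n_1\to\infty$. Also $n_1\le7M$.

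Let $N'\le N$ be the largest scale with $M_{N'}\le n_1/10$. Then $N'\to\infty$. Moreover $\log n_1=o(N')$, because either $N'=N$ or $n_1<10M_{N'+1}$.

Take shortest blocks at scale $N'$ around $0$ and around $n_1$. By (7.1), applied to $u^*$ and to $u$, both are resonant at that scale. They are disjoint, together with their outer windows. So their phases are at least $\kappa(2n_1)^{-\tau}=e^{-o(N')}$ apart. This contradicts Lemma 7.4 at scale $N'$. $\square$

### 7.5 Proving (A1) and (A2)

Put $z_*=(\theta_*,t_*,s_*)$, with $s_*=K_*(\theta_*)$. Consider on $\Lambda_*$ the equations $y_0=s$ and $\Phi_n(y)=E_n$, $n\ne0$. By Lemma 7.5 they have a unique solution $X(\theta,t,s,E)$ near the orbit, with moderate derivatives. This holds when $(\theta,t,s)$, $E$ and the family are within $1/R$ of $z_*$, $0$ and $f$. Define
$$g(\theta,t,s)=\Phi_0(X(\theta,t,s,0)),\qquad G(\theta,t,y)=\Phi_0\big(X(\theta,t,y_0,E(y))\big).$$

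The difference $G-g$ is negligible in $C^4$. The derivative $g_s$ is the Schur complement of the Jacobian at site $0$. So, up to negligible errors, $|g_s|\ge1/\|J^{-1}\|$ at points of a torus. Using $u^*$, we also see that $g(z_*)$ and $g_s(z_*)$ are negligible. Finally, adding to $f$ a function supported over a small ball about $\theta_*$ adds the same function to $g$.

**Lemma 7.6.** *Some $\partial_s^jg(z_*)$ with $2\le j\le12$ is not negligible.*

*Proof.* Otherwise choose a negligible $\varsigma$ such that $\varsigma^2$ exceeds $\epsilon$ and all $|\partial^j_sg(z_*)|$, $1\le j\le12$. Let $t=t_*-\varsigma/2$. Compare the perturbations $0$ and $h\chi_0$, where $h=\varsigma/R$.

By Lemma 7.3, the two tori take values $s_1,s_2$ at $\theta_*$ within $\varsigma^{1/11}$ of $s_*$. On that interval $|g_s(\theta_*,t,\cdot)|\le R\varsigma$. But $g(\theta_*,t,s_1)$ and $g(\theta_*,t,s_2)+h$ are both $O(R\epsilon)$. So $\varsigma/R\le R\varsigma^{12/11}$, which is impossible. $\square$

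Let $j$ be the least such order. On a small interval $Y$ of length $1/R$ centred at $s_*$, Taylor's formula gives
$$|g(\theta_*,t_*,s)|\ge|s-s_*|^j/R-\text{negligible}.\tag{7.3}$$
Choose a ball $I$ about $\theta_*$, of radius $1/R$, with two properties.

- The balls $2I+n\omega$, $|n|\le30M$, are disjoint.
- $|g|\ge1/R$ for $s\in\partial Y$ and $\theta\in2I$, for all pairs $(\tilde f,t)$ within $1/R$ of $(f,t_*)$.

Along admissible paths in this neighbourhood, the orbit on $\Lambda_*$ equals $X(\theta,t,x_0,E(x))$ as long as $x_0\in Y$, by continuity. So $G$ vanishes on it, and therefore $x_0$ never reaches $\partial Y$. By (7.1), $G$ is a relation of moderate range and size. This is (A2).

Here and below, we extend functions to all $y$ by composing with smooth cutoffs that are inactive near the orbit.

For (A1), consider two kinds of phases $\theta\notin\frac12I$.

First suppose that $\theta_n\notin\frac14I$ for all $|n|\le5M$. Compare a shortest block around $0$ with a shortest block around $0$ over $\theta_*$. Their phases are $1/R$ apart. By Lemma 7.4, $\|J^{-1}\|\le R$. Solving $\Phi(y)=E$ gives a relation $y_0-P$ near $\theta$ that depends on $y$ only through $E(y)$. So $\partial_yP$ is negligible. The relation holds on the torus, again by continuity.

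Next suppose that $\theta_n\in I$ for some $0<|n|\le5M$. Then $\theta\notin I$, and we take $P=X_{-n}(\theta_n,t,y_n,E)$. Its dependence on $y_n$ is moderate, and the remaining dependence on $y$ is negligible.

Both kinds of relation are contracting for a weight equal to $1$ on $I$ and to a small $1/R$ elsewhere. Each phase outside $\frac12I$ has a neighbourhood of radius $1/R$ of one of the two kinds. A partition of unity gives (A1).

### 7.6 Proving (A3)

For $\theta\in\bar I\setminus\frac14I$, the block $\Lambda_*$ over $\theta$ is not resonant, by Lemma 7.4. So $K_*(\theta)$ is negligibly close to a zero of $g$ with $|g_s|\ge1/R$. Choose $T=[t_0,t_1]$ centred at $t_*$, of length $1/R$, so short that these zeros continue over $T$ with the same kind of bound, and that Section 7.5 applies on $T$.

By Lemma 7.2, $K_{t_0}$ is negligibly close on all of $\bar I$ to a branch of $g(\cdot,t_0,\cdot)$ with $|g_s|\ge1/R$. By continuity in $t$, this branch agrees with the previous zeros outside $\frac14I$.

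By (7.2), every family within a sufficiently small distance $\varsigma=1/R$ of $f$ has a hyperbolic torus up to time $t_0$, close to that of $f$. So its pairs with $t\in T$, before its own breakdown, are admissible.

Lemma B.1 gives an arbitrarily small perturbation $\tilde g$ of $g$, of size $1/R$, which is a $1/R$-model. We realize it by adding $\tilde g-g$, cut off over $2I$, to $f$. The new family satisfies (A1)–(A3) with $\eta=1/R$ and negligible errors. For large $N$ these errors are smaller than $\eta^A$.

By Lemma 4.1, the same holds throughout a small ball around the new family, with $\eta$ replaced by a power of itself. This proves Proposition 6.2, and with it Theorem 2.1. $\square$

## Appendix A. The inductive construction

We prove Lemma 6.3. Let $N_0$ be a power of $1/\eta$ such that all functions $1/N_0$-close to $g$ in $C^4$ are $1/N_0$-models. The exponents $C$ below do not depend on $b$. We choose $b$ first, then $A$ large and $\eta$ small.

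At level $k$ we have a ball $I_k$, an interval $T_k$ starting at $t_0$, and a model $g_k$ on $\bar I\times T\times\mathbb R$. We also have two relations of range $2N_k$ and size $N_{k+1}$:

- a contracting relation $y_0-P_k$ over $(\mathbb T^d\setminus\frac12I_k)\times T_k$;
- a relation $G_k=g_k+\mathcal E_k$ over $I_k\times T_k$, with $\|\mathcal E_k\|_{C^4}\le\epsilon_k$.

Level $0$ is given by the assumptions. Let $(\theta^k,t^k,s^k)$ be the terminal point of $g_k$, and $\xi_k$ its branch. Write $N=N_{k+1}$ and $r=r_{k+1}$, and set
$$I_{k+1}=B(\theta^k,r),\qquad T_{k+1}=[t_0,t^k+r^8].$$

**Constructing $P_{k+1}$.** Over $(I_k\setminus\frac12I_{k+1})\times T_{k+1}$, the branch $\xi_k$ continues with $|\partial_sg_k|\ge r^3$. For any $(y_n)_{n\ne0}$, the equation $G_k=0$ has a unique root $y_0=\hat P$ within $r^4$ of $\xi_k$. It satisfies $\|\partial_y\hat P\|\le2\epsilon_kr^{-3}\le\eta/2$.

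The torus lies on this root. At $t_0$ this follows from (A3), from $|g_k|\le\epsilon_k$ on the torus, and from $|\partial_sg_k|\ge N_0^{-2}$ on the branch. For later $t$ it follows by continuity.

At the orbit, $\partial_y(y_0-\hat P)=\partial_yG_k/\partial_{y_0}G_k$. So $y_0-\hat P$ is a contracting relation. Put
$$P_{k+1}=\chi\hat P+(1-\chi)P_k,$$
where $\chi(\theta)$ is supported in $I_k$ and equals $1$ on $\frac12I_k$. This has range $2N_k$ and size $N^C$.

**Constructing $G_{k+1}$.** If $\theta\in I_{k+1}$, then $\theta_n\notin I_{k+1}$ for $0<|n|\le N$. Given $y$, let $\hat y$ solve
$$\hat y_n=P_{k+1}\big(\theta_n,t,(\hat y_{n+i})_i\big)\quad(0<|n|\le N),\qquad\hat y_n=y_n\quad\text{otherwise}.$$
This is a contraction in the weighted norm. So $\hat y$ exists, has derivatives up to order $5$ bounded by $N^C$, and equals $x$ when $y=x$. Define $G_{k+1}(\theta,t,y)=G_k(\theta,t,\hat y)$. It has range at most $2N$.

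Linearize at $x$ in a direction $u$, and let $\hat u$ be the image. The difference $\hat u-u$ vanishes at $0$ and outside the window. It solves the linearized fixed-point equation, with source terms bounded by $N^C\max_{|n|\le2N}|(Hu)_n|$. Since
$$(\partial_yG_{k+1}-\partial_yG_k)\cdot u=\partial_y\mathcal E_k\cdot(\hat u-u),$$
$G_{k+1}$ is a relation, and $\|\psi_{k+1}-\psi_k\|_1\le N^C\epsilon_k\le\epsilon_k^{1/2}$. All sizes are at most $N^C$, which is at most $N_{k+2}$ once $b\ge C$.

**Constructing $g_{k+1}$.** Put $g_{k+1}(\theta,t,s)=G_{k+1}(\theta,t,s\mathbf e_0)$. Two inputs with the same $y_0$ give outputs that differ by at most $N^C$ in the window. Each step of length $2N_k$ inwards from its ends halves the weighted difference. Hence
$$|\mathcal E_{k+1}|\le N^C\,2^{-N/(2N_k)}.$$
Interpolation with the $C^5$ bound gives $\|\mathcal E_{k+1}\|_{C^4}\le\epsilon_{k+1}$.

The difference $g_{k+1}-g_k=\mathcal E_k(\theta,t,\hat y)$ has $C^4$ norm at most $N^C\epsilon_k$. Extend it to $\bar I\times T\times\mathbb R$, losing another power of $N$. Then
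$$\|g_{k+1}-g_k\|_{C^4}\le\epsilon_k^{1/2}.$$
So all $g_k$ are $1/N_0$-models. By Lemma 4.1 the terminal point moves by much less than $r^8$. This keeps the balls and intervals nested, and closes the induction.

The limit $g_\infty=\lim g_k$ satisfies items 1 and 2. In item 3, we have $|D|\ge\epsilon_k^{1/20}/N_0$ at time $t$ and at all earlier times. So $|g_\infty|>3\epsilon_k^{1/2}$ at $\xi\pm\epsilon_k^{1/3}$. The torus starts between these two values, as above, and by item 2 it cannot cross them. $\square$

## Appendix B. Perturbing the scalar equation

We use the terminology of Section 7. The function $g$ is defined, with moderate $C^{p+13}$ norm, on a $1/R$-neighbourhood of the box $\bar I\times T\times Y$, whose sides have length $1/R$.

**Lemma B.1.** *Suppose that:*

1. *$g(z_*)$ and $g_s(z_*)$ are negligible, and (7.3) holds;*
2. *$|g|\ge1/R$ when $s\in\partial Y$;*
3. *at time $t_0$ there is a branch over $\bar I$ with $|g_s|\ge1/R$, and over $\bar I\setminus\frac14I$ it continues through $T$ with the same bound.*

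*Then, for any $\varsigma=1/R$, there is a $\tilde g$ with $\|\tilde g-g\|_{C^p}\le\varsigma$ which is a $1/R$-model after a cutoff in $s$. Its branch continues the given one.*

*Proof.* We make several perturbations of size $1/R$, each small enough to preserve what came before. We keep the name $g$. Call a branch *regular* if $g_s\ne0$ on it. We use the following observation.

$(*)$ At a fixed time, the graph of a regular branch is open and closed in the zero set of $g$. So it contains every connected piece of the zero set that it meets.

**Step 1: forcing a breakdown.** Add a linear function of $\theta-\theta_*$ to make $g_\theta(z_*)$ non-negligible. At time $t_*$, the zero set in a box of size $1/R$ about $z_*$ is then a connected graph.

Next add a much smaller multiple of $(s-s_*)^2$ to make $g_{ss}(z_*)$ non-negligible. The connected piece now contains a point with $g_s=0$. By (7.3), it also contains all zeros over $(\theta_*,t_*)$. By $(*)$, there is no regular branch at time $t_*$.

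**Step 2: making critical points nondegenerate.** In the space of $3$-jets, let $Z$ be the set of critical jets. It has codimension $d+2$. Let $Z'\subset Z$ be the set of those that are not $\eta$-nondegenerate for any $\eta>0$. It is closed and semialgebraic, of codimension at least $d+3$.

By [W], the $\nu$-neighbourhood of such a set occupies at most a fraction $C(\nu/\varsigma')^{d+3}$ of any ball of radius $\varsigma'$. Add to $g$ a random cubic polynomial with coefficients of size $\varsigma'=1/R$. Take a net of $(R/\nu)^{d+2}$ points in the box. The probability that some jet of $g$ comes within $\nu$ of $Z'$ is at most $R\nu$. So we can arrange that all jets stay $1/R$ away from $Z'$.

A positive semialgebraic function of $X$ is at least $X^{-C}$ for large $X$ [BCR, §2.6]. Hence all moderate jets in $Z$ at distance $1/R$ from $Z'$ are $1/R$-nondegenerate. By the inverse function theorem, the critical points are $1/R$ apart. Moreover, every point whose jet is negligibly close to $Z$ is negligibly close to a critical point.

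**Step 3: separating the critical times.** There are moderately many critical points $z_i$. Replace $g$ by $g(\theta,t+\sum_i\alpha_i\chi_i(z),s)$, where the $\chi_i$ are disjoint bump functions equal to $1$ near $z_i$. This shifts the $i$-th critical time by $-\alpha_i$. Choosing the small numbers $\alpha_i$ one at a time, we make the critical times $1/R$ apart.

**Step 4: following the branch.** The given branch stays in $Y$. It continues as a regular branch up to a first time $t_c\in[t_0+1/R,\,t_*]$, at which $\inf|g_s|$ tends to $0$.

Let $z$ be a point on it with $g_s$ negligible. By hypothesis 3 its phase lies in $\frac14I$. The matrix $\partial_{(\theta,s)}(g,g_s)$ has a negligible singular value at $z$. Otherwise the zero set near $z$ would be a connected piece containing a point with $g_s=0$, contrary to $(*)$. So the jet at $z$ is negligibly close to $Z$, and $z$ is negligibly close to a critical point $z'=(\theta',t',s')$.

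The function $g(\theta',t',\cdot)$ has a zero of order $2$ or $3$ at $s'$. So, for small $\nu=1/R$, it has no other zero within $\nu$ of $s'$. Also, $g\ne0$ at $s'\pm\nu$ for all $(\theta,t)$ within $\nu^3/R$ of $(\theta',t')$. The branch is therefore trapped near $s'$ there.

If $t'<t_c$, the branch would pass through $z'$, which is impossible. Thus $t'\ge t_c$, and $t'-t_c$ is negligible. By Step 3 there is only one such critical point, which we call $z_c$.

For fixed $N$, take a limit of points of the branch with $t\to t_c$ and $g_s\to0$. By $(*)$ the limit is critical. So it is $z_c$, and the time of $z_c$ is exactly $t_c$.

Finally, $z_c$ is terminal. In case (S), the trapped regular branch forces $\mathcal D>0$ for all nearby $\theta$ and $t<t_c$. In case (F), $(*)$ forces $\mathcal D\ne0$ for $t<t_c$. Either way, $a$ and $Q$ have the required signs.

The lower bound on $|D|$ follows from (4.3) within distance $1/R$ of $z_c$. Farther away, we have shown that $D$ is not negligible. $\square$
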